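\documentclass[a4paper]{article}

\usepackage[utf8]{inputenc}
\usepackage[width=15cm,height=22cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{open}[proposition]{Open problem}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}

\newcommand{\step}[2]{\par\medskip\noindent\emph{Step #1: #2.}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Cx}{\mathbb{C}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
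\newcommand{\cX}{\mathcal{X}}
\newcommand{\bphi}{\bar\phi}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{The minimal time of local controllability of the water tank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We determine the minimal time of local controllability of a one-dimensional water tank, modeled by the Saint-Venant equations and controlled by its acceleration.
This answers a question of Coron.
The best known lower bound was $2T_*$, where $T_*$ is the time a wave needs to cross the tank.
We prove that the minimal time is $(2+\tau^*)T_*$, where $\tau^* \in (0.43,0.44)$ is defined by a shortest path problem in the plane.
First, we express the quadratic part of the dynamics as a differential functional, whose behavior changes at $\tau^*$.
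Second, above the threshold, we prove local exact controllability between $\CC^1$ states, without loss of derivatives.
Third, below the threshold, we prove an obstruction, which is measured by a nonlinear function of the state.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{The water tank system}

We study a tank of length $L$, partly filled with water, which moves along a horizontal line.
In the shallow water approximation, its motion is governed by
\begin{equation} \label{eq:tank}
\begin{cases}
H_t + (Hv)_x = 0, & x \in [0,L], \\
v_t + \left(gH + \frac12 v^2\right)_x = -u(t), & x \in [0,L], \\
v(t,0) = v(t,L) = 0, \\
\dot s = u, \quad \dot D = s.
\end{cases}
\end{equation}
Here $H$ is the height of the water, $v$ its velocity relative to the tank, and $g$ the gravity.
The position and the velocity of the tank are $D$ and $s$.
Its acceleration $u(t) \in \R$ is the only control.

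We work near the equilibrium $(H,v,s,D) = (H_e,0,0,0)$, where $H_e > 0$.
Small waves cross the tank in time
\begin{equation}
T_* := \frac{L}{\sqrt{gH_e}}.
\end{equation}
After a change of units, we assume throughout that $L = g = H_e = 1$, so that $T_* = 1$.

\subsection{Local controllability}

We use classical solutions, as in \cite{Coron2002} and \cite[Section 6.3]{Coron2007}.

\begin{definition}[State]
A \emph{state} is a tuple $Y = (H,v,s,D) \in \CC^1([0,1])^2 \times \R^2$ such that $H > 0$, $\int_0^1 H = 1$, $v(0) = v(1) = 0$ and $H_x(0) = H_x(1)$.
Its \emph{size} is
\begin{equation}
|Y| := \|H-1\|_{\CC^1} + \|v\|_{\CC^1} + |s| + |D|.
\end{equation}
\end{definition}

The condition on $H_x$ is forced by \eqref{eq:tank}, which gives $H_x = -u$ on both walls.

\begin{definition}[Trajectory]
A \emph{trajectory on $[0,T]$} is a solution to \eqref{eq:tank} with $u \in \CC^0([0,T])$ and $H, v \in \CC^1([0,T]\times[0,1])$, whose value $Y(t)$ at each time is a state.
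Its \emph{size} is the maximum of $|Y(t)| + |u(t)|$ over $[0,T]$.
\end{definition}

\begin{definition}[Local controllability]
System \eqref{eq:tank} is \emph{locally controllable in time $T$} if, for each $\varepsilon > 0$, there is $\delta > 0$ such that any two states of size at most $\delta$ are joined by a trajectory on $[0,T]$ of size at most $\varepsilon$.
The \emph{minimal time} $T_{\min}$ is the infimum of such times $T$.
\end{definition}

Dubois, Petit and Rouchon \cite{DPR1999} observed that the linearization of \eqref{eq:tank} at the equilibrium is not controllable: half of the wave modes do not feel the control.
Coron \cite{Coron2002} proved that the nonlinear system is nevertheless locally controllable when $T$ is large enough, and he asked for the value of the minimal time (see \cite{Coron2007_Open}).
Coron, Koenig and Nguyen \cite{CKN2024} proved that local controllability fails for $T < 2$.
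To our knowledge, the best available bounds were therefore
\begin{equation}
2 \leq T_{\min} < +\infty.
\end{equation}
The value $2$ is a natural candidate, since it is the period of the free linear waves.
We show that the minimal time is strictly larger.

\subsection{A shortest path problem}

The answer involves the complete Riemannian metric on $\Cx$ known as Hamilton's cigar \cite{Hamilton1988}.
Unless stated otherwise, the \emph{length} of a Lipschitz curve $W$ in $\Cx$ is
\begin{equation} \label{eq:cigar}
\int \frac{|W'(t)|}{\sqrt{1+|W(t)|^2/4}} \dd t,
\end{equation}
and $\dist$ is the associated distance.

\begin{definition}[Threshold] \label{def:tau}
A number $\tau \in [0,1]$ is \emph{feasible} if there is $a \in \R$ such that
\begin{equation} \label{eq:feasible}
\dist\big( i(a+1-\tau), \, a e^{i\tau/2} \big) \leq \tau.
\end{equation}
We denote by $\tau^*$ the infimum of the feasible numbers.
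\end{definition}

We check in Proposition~\ref{p:tau} that $0.43 < \tau^* < 0.44$.

\subsection{Main results}

The following theorem combines the \textbf{controllability result} of Theorem~\ref{thm:yes} and the \textbf{obstruction} of Theorem~\ref{thm:no}.

\begin{theorem} \label{thm:main}
System \eqref{eq:tank} is locally controllable in every time $T > 2+\tau^*$, and in no time $T < 2+\tau^*$.
Thus, in physical units,
\begin{equation}
T_{\min} = (2+\tau^*) \frac{L}{\sqrt{gH_e}}.
\end{equation}
\end{theorem}

\subsubsection{Controllability above the threshold}

\begin{theorem} \label{thm:yes}
Let $T > 2+\tau^*$.
There are $C, \delta_0 > 0$ such that, for all states $Y^0, Y^T$ with $|Y^0| + |Y^T| \leq \delta_0$, there is a trajectory on $[0,T]$ from $Y^0$ to $Y^T$ of size at most $C (|Y^0| + |Y^T|)^{1/2}$.
\end{theorem}

The exponent $1/2$ cannot be improved (see Remark~\ref{rk:exponent}).

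\begin{remark}[Comparison with Coron's theorem]
As in \cite{Coron2002}, we use Coron's return method: we work near a motion which leaves the equilibrium and comes back to it.
In \cite{Coron2002}, this motion is a slow deformation towards a tilted steady state, which takes a long time.
Ours is built from an almost optimal curve for \eqref{eq:feasible}.
\end{remark}

\subsubsection{An obstruction below the threshold}

\begin{theorem} \label{thm:no}
Let $0 < T < 2+\tau^*$.
There are $\varepsilon > 0$ and a sequence of smooth states with $s = D = 0$, converging to the equilibrium in $\CC^\infty$, none of which can be reached from the equilibrium by a trajectory on $[0,T]$ of size at most $\varepsilon$.
\end{theorem}

For trajectories starting from the equilibrium, smallness of $\|u\|_{\CC^0}$ implies smallness of the size, by the usual $\CC^1$ well-posedness estimates (see e.g.\ \cite{CKN2024}).
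So one could equivalently put the bound on the control alone.

\begin{remark}[Comparison with earlier obstructions]
The lower bound of \cite{CKN2024} comes from a coercive quadratic form, as do the bounds of \cite{BeauchardMorancey2014,Coron2006} for Schr\"odinger equations.
In these works, some linear function of the final state has a sign at second order.
For the tank, no such function exists when $T > 2$ (see Remark~\ref{rk:linear}).
We use instead the difference between a maximum and a minimum.
\end{remark}

\subsubsection{Origin of the threshold}

Our strategy has parallels in the work of Beauchard and Marbach \cite{BM2026} on finite-dimensional systems.
They take the control to be a derivative of a compactly supported profile $\phi$.
This cancels the linear terms and turns the first nonlinear ones into \emph{differential functionals} of $\phi$ \cite[Section 3.1]{BM2026}.
In \cite[Section 6]{BM2026}, a single variational problem for such a functional gives a sharp threshold, with an obstruction on one side and controllability on the other.

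For the tank, the controls which take the linearized system from the equilibrium to itself are known from \cite{DPR1999}.
They read $u = \phi'' + \phi''(\cdot - 1)$, with $\phi$ supported in $[0,T-1]$.
The uncontrollable modes are described by a $1$-periodic function, defined up to a constant.
We show that, at second order, this function is proportional to
\begin{equation} \label{eq:Q}
\cQ[\phi](t) := \sum_{n \in \Z} \phi'(t+n) \big( \phi'(t+n) + \phi(t+n-1) - \phi(t+n+1) \big).
\end{equation}
A profile with $\cQ[\phi] = 1$ thus produces a motion which returns to the equilibrium up to cubic terms.

Let $T = 2+\tau$ with $0 < \tau < 1$.
On $[\tau,1]$, the equation $\cQ[\phi] = 1$ reduces to $(\phi')^2 = 1$.
Since $\phi'$ is continuous, $\phi$ varies by exactly $1-\tau$ on this interval.
This variation must be undone on $[0,\tau]$ and $[1,1+\tau]$, where the same equation limits the speed of $\phi$.
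Condition \eqref{eq:feasible} says that there is enough time to do so.

Our arguments leave the critical case undecided.

\begin{open}
Is system \eqref{eq:tank} locally controllable in time exactly $2+\tau^*$?
\end{open}

\subsection{Structure of the article}

Section~\ref{s:prereq} rewrites the system and computes its second-order expansion.
Then:
\begin{itemize}
\item Section~\ref{s:Q} studies the functional $\cQ$ on both sides of the threshold;
\item Section~\ref{s:yes} proves Theorem~\ref{thm:yes};
\item Section~\ref{s:no} proves Theorem~\ref{thm:no}, and does not depend on Section~\ref{s:yes}.
\end{itemize}
Appendix~\ref{s:app} collects the standard tools used in Section~\ref{s:yes}.

\section{Prerequisites}
\label{s:prereq}

We write $\Omega := [0,T] \times [0,1]$ and $\Sigma := \R \times [0,1]$, with coordinates $(t,m)$.

\subsection{Lagrangian coordinates}

We label each water particle by the mass $m$ lying to its left.
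Given a state, let $X$ be the inverse of $x \mapsto \int_0^x H$ and set
\begin{equation} \label{eq:lagr}
w^0(m) := D + X(m) - m, \qquad w^1(m) := s + v(X(m)).
\end{equation}
These are the displacement and the velocity of the particle in a fixed frame.
We call a pair $(w^0,w^1) \in \CC^2([0,1]) \times \CC^1([0,1])$ \emph{compatible} if $w^0_m > -1$ and each of the functions $w^0$, $w^1$ and $(1+w^0_m)^{-3} w^0_{mm}$ takes the same value at $m = 0$ and at $m = 1$.

\begin{lemma} \label{l:lagr}
Formula \eqref{eq:lagr} defines a bijection from states onto compatible pairs.
Applied at each time, it maps trajectories bijectively onto the pairs $(w,w_t)$, where $w \in \CC^2(\Omega)$ satisfies $w_m > -1$ and
\begin{gather}
\label{eq:wave} w_{tt} = (1+w_m)^{-3} w_{mm}, \\
\label{eq:walls} w(t,0) = w(t,1).
\end{gather}
Near the equilibrium, the size of a state is comparable to $\|w^0\|_{\CC^2} + \|w^1\|_{\CC^1}$, and the size of a trajectory is comparable to $\|w\|_{\CC^2(\Omega)}$.
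\end{lemma}

\begin{proof}
One has $1 + w^0_m = 1/(H \circ X)$ and $(1+w^0_m)^{-3} w^0_{mm} = -H_x \circ X$, so the pair is compatible.
The inverse map is given by $D = w^0(0)$, $s = w^1(0)$, $X = m + w^0 - D$, $H \circ X = 1/X_m$ and $v \circ X = w^1 - s$.

Along a trajectory, the function $\int_0^x H$ has partial derivatives $-Hv$ and $H$.
So it is $\CC^2$, as is $X$, and $X_t = v \circ X$.
Hence $w_{tt} = u + (v_t + v v_x) \circ X$, and the second line of \eqref{eq:tank} is equivalent to \eqref{eq:wave}.
Conversely, given $w$, set $u := w_{tt}(\cdot,0)$.
The first line of \eqref{eq:tank} then follows from $X_{mt} = X_{tm}$.
The comparison of the sizes is read from these formulas.
\end{proof}

The control no longer appears.
We look for solutions to the wave equation \eqref{eq:wave}, with prescribed data at $t = 0$ and $t = T$, under the single boundary condition \eqref{eq:walls}.

\subsection{Riemann invariants}

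Let $\lambda(e) := (1+e/3)^{-3} = 1 - e + O(e^2)$.
Define $z = (z_1,z_2)$ by
\begin{equation} \label{eq:z}
z_1 + z_2 = \tfrac32 w_t, \qquad z_1 - z_2 = 3 \big( (1+w_m)^{-1/2} - 1 \big).
\end{equation}
Then $\lambda(z_1-z_2) = (1+w_m)^{3/2}$.
Consider the system
\begin{equation} \label{eq:riemann}
\partial_m z_1 + \lambda(z_1-z_2) \partial_t z_1 = 0, \qquad
\partial_m z_2 - \lambda(z_1-z_2) \partial_t z_2 = 0.
\end{equation}
The sum of these equations says that $\partial_m (w_t) = \partial_t (w_m)$, and their difference is \eqref{eq:wave}.
So the small $\CC^1$ solutions to \eqref{eq:riemann} correspond to the small $\CC^2$ solutions to \eqref{eq:wave}, up to an additive constant in $w$.
We set
\begin{equation}
(\cB z)(t) := (z_1+z_2)(t,1) - (z_1+z_2)(t,0), \qquad \cD z := \int_0^T (z_1+z_2)(t,0) \dd t,
\end{equation}
so that
\begin{equation} \label{eq:BD}
\cB z = \frac32 \frac{\mathrm{d}}{\mathrm{d}t} \int_0^1 w_m \dd m, \qquad \cD z = \frac32 \big( w(T,0) - w(0,0) \big).
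\end{equation}
Formula \eqref{eq:z} also associates with each compatible pair a function $z \in \CC^1([0,1];\R^2)$.
For this function,
\begin{equation} \label{eq:compat}
z_1 + z_2 \quad \text{and} \quad \frac{\partial_m (z_1-z_2)}{\lambda(z_1-z_2)} \quad \text{each take the same value at } m = 0 \text{ and } m = 1.
\end{equation}

\subsection{Profiles and second-order expansion}

A \emph{profile} is a function $\phi \in \CC^1(\R;\R)$ whose derivative has compact support.
The sum \eqref{eq:Q} is then locally finite.
For a compactly supported function $g$, we write $\Pi g := \sum_{n \in \Z} g(\cdot + n)$.

On $\Sigma$, let $\xi_1 := t-m$ and $\xi_2 := t+m-1$.
We define
\begin{align}
\cF[\phi] & := \big( \phi'(\xi_1), \, \phi'(\xi_2) \big), \qquad \cE[\phi] := \phi'(\xi_1) - \phi'(\xi_2), \\
\cS[\phi] & := \Big( \phi''(\xi_1) \big( m \phi'(\xi_1) - \tfrac12 \phi(\xi_2) \big), \ \phi''(\xi_2) \big( (m-1) \phi'(\xi_2) + \tfrac12 \phi(\xi_1) \big) \Big).
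\end{align}
The next lemma shows that $\eta \cF[\phi] + \eta^2 \cS[\phi]$ solves \eqref{eq:riemann} up to terms of order $\eta^3$.

\begin{lemma} \label{l:second}
Let $\phi$ be a $\CC^3$ profile.
Then
\begin{gather}
\label{eq:S-pde}
(\partial_m + \partial_t) \cS_1[\phi] = \cE[\phi] \, \phi''(\xi_1), \qquad (\partial_m - \partial_t) \cS_2[\phi] = - \cE[\phi] \, \phi''(\xi_2), \\
\label{eq:S-bord}
\cB \cF[\phi] = 0, \qquad \Pi \cB \cS[\phi] = \cQ[\phi]'.
\end{gather}
Assume that $\phi'$ is supported in a compact interval $J \subset (0,T-1)$.
Then $\cF_j[\phi]$ and $\cS_j[\phi]$ are supported in $\{\xi_j \in J\}$, $\cB \cS[\phi]$ is supported in $J + [0,1]$, and $\cD \cF[\phi] = 2 \int_\R \phi'$.
\end{lemma}

\begin{proof}
Only the second identity of \eqref{eq:S-bord} is not immediate.
Evaluating at $m = 1$ and $m = 0$ gives
\begin{equation}
\cB \cS[\phi](t) = \phi''(t-1) \big( 2\phi'(t-1) - \phi(t) \big) + \phi''(t) \phi(t-1).
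\end{equation}
Hence $\Pi \cB \cS[\phi] = \Pi \big( \phi'' (2\phi' + \phi(\cdot-1) - \phi(\cdot+1)) \big)$.
The derivative of \eqref{eq:Q} is the sum of this expression and of $\Pi \big( \phi' \phi'(\cdot-1) - \phi' \phi'(\cdot+1) \big)$, which vanishes.
\end{proof}

A boundary error with zero periodization can be removed by a free wave.

\begin{lemma} \label{l:free}
Let $J$ be a compact interval.
Let $g \in \CC^0(\R)$ be supported in $J + [0,1]$, with $\Pi g = 0$.
Then $k := \sum_{n \geq 0} g(\cdot - n)$ is supported in $J$, and $\cB (0,k(\xi_2)) = g$.
\end{lemma}

\begin{proof}
Clearly $k(t) = 0$ for $t \leq \min J$.
For $t \geq \max J$, one has $k(t) = -\sum_{n \geq 1} g(t+n) = 0$.
Finally, $\cB(0,k(\xi_2)) = k - k(\cdot-1) = g$.
\end{proof}

\section{The differential functional}
\label{s:Q}

\subsection{Reduction to plane curves}

\begin{lemma} \label{l:curve}
Let $\tau \in (0,1)$ and let $\phi$ be a profile supported in $[0,1+\tau]$.
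For $t \in [0,\tau]$, set
\begin{equation} \label{eq:ZW}
Z(t) := \phi(t) + i \phi(t+1), \qquad W(t) := e^{it/2} Z(t).
\end{equation}
Then $W(0) = i\phi(1)$, $W(\tau) = \phi(\tau) e^{i\tau/2}$, and
\begin{equation} \label{eq:Q-W}
\cQ[\phi] = |W'|^2 - \tfrac14 |W|^2 \quad \text{on } [0,\tau], \qquad \cQ[\phi] = (\phi')^2 \quad \text{on } [\tau,1].
\end{equation}
\end{lemma}

\begin{proof}
For $t \in [\tau,1]$, both $\phi$ and $\phi'$ vanish at $t+n$ for all $n \neq 0$.
For $t \in [0,\tau]$, only $n = 0$ and $n = 1$ contribute to \eqref{eq:Q}.
Their sum is $|Z'|^2 + \im(\overline{Z} Z') = |Z' + \frac{i}{2} Z|^2 - \frac14 |Z|^2$.
\end{proof}

So $\cQ[\phi] = 1$ on $[0,\tau]$ exactly when $W$ has unit speed for the metric \eqref{eq:cigar}.

\subsection{Location of the threshold}

We use the map $\Phi(W) := W / \sqrt{1+|W|^2/4}$.
It stretches angular directions by $(1+|W|^2/4)^{-1/2}$ and radial ones by the cube of this factor.
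Therefore
\begin{equation} \label{eq:Phi}
|\Phi(W_1) - \Phi(W_2)| \leq \dist(W_1,W_2).
\end{equation}

\begin{lemma} \label{l:ab}
Assume that \eqref{eq:feasible} holds with $\tau \leq 0.44$, and let $b := a+1-\tau$.
Then $a < -0.1$, $b > 0$, $\Phi(|a|) + \Phi(b) > 0.54$, and
\begin{equation} \label{eq:nec}
\tau \geq \sqrt{1-\tau^2/4} \, (1-\tau) \sin \frac{\pi+\tau}{4}.
\end{equation}
\end{lemma}

\begin{proof}
Let $A := \Phi(|a|)$ and $B := \Phi(|b|)$.
The lines $i\R$ and $e^{i\tau/2}\R$ make an angle $\frac{\pi-\tau}{2}$, so \eqref{eq:Phi} gives $\max\{A,B\} \cos \frac\tau2 \leq \tau$.
If $ab \geq 0$, then $\max\{|a|,|b|\} \geq 0.56$ and the left-hand side exceeds $0.52$, which is impossible.
Hence $a < 0 < b$ and $|a| + b = 1-\tau$.

The two points of \eqref{eq:feasible} are thus seen from the origin under the angle $\frac{\pi+\tau}{2} \geq \frac\pi2$.
By \eqref{eq:Phi},
\begin{equation}
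\max\{A,B\} \leq \tau \qquad \text{and} \qquad (A+B) \sin \frac{\pi+\tau}{4} \leq \tau.
\end{equation}
Now $A = |a| \sqrt{1-A^2/4} \geq |a| \sqrt{1-\tau^2/4}$, and likewise for $B$.
This proves \eqref{eq:nec}.
Since $\sqrt{1-\tau^2/4} > 0.975$, we also get $A + B > 0.54$ and $b < 0.452$, so that $|a| > 0.1$.
\end{proof}

\begin{proposition} \label{p:tau}
One has $0.43 < \tau^* < 0.44$.
For each $\tau \in (\tau^*,0.44]$, there is $a \in \R$ for which the inequality \eqref{eq:feasible} is strict.
\end{proposition}

\begin{proof}
The right-hand side of \eqref{eq:nec} is continuous and decreasing on $[0,1]$, and it exceeds $0.433$ at $\tau = 0.43$.
So $\tau^* > 0.43$.
For $a = -\frac{1-\tau}{2}$, the segment between the two points of \eqref{eq:feasible} has Euclidean length $(1-\tau) \sin \frac{\pi+\tau}{4}$.
This is less than $0.438$ at $\tau = 0.44$.
So $\tau^* < 0.44$.

Let $\tau \in (\tau^*,0.44]$.
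Choose $\tau' < \tau$ and $a'$ satisfying \eqref{eq:feasible}.
By Lemma~\ref{l:ab}, $|a'| < 1$.
Let $r := \frac{1-\tau}{1-\tau'} < 1$ and $a := r a'$.
Multiplication by $r$ does not increase the length \eqref{eq:cigar}, so $\dist(i(a+1-\tau), a e^{i\tau'/2}) \leq \tau'$.
A circular arc of length at most $\frac{\tau-\tau'}{2}$ joins $a e^{i\tau'/2}$ to $a e^{i\tau/2}$, and the claim follows.
\end{proof}

\subsection{A coercivity inequality for \texorpdfstring{$\tau < \tau^*$}{tau < tau*}}

For a continuous $1$-periodic function $h$, let
\begin{equation} \label{eq:Delta}
\Delta_\tau(h) := \max_{\R} h - \min_{[\tau,1]} h.
\end{equation}
This quantity is nonnegative, invariant under the addition of constants, and $2$-Lipschitz for the uniform norm.

\begin{proposition} \label{p:coercive}
Let $0 < \tau < \tau^*$.
There is $c > 0$ such that every profile $\phi$ supported in $[0,1+\tau]$ satisfies
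\begin{equation}
\Delta_\tau(\cQ[\phi]) \geq c \|\phi'\|_{\infty}^2.
\end{equation}
\end{proposition}

\begin{proof}
Otherwise, there are such profiles $\phi_n$ with $\|\phi_n'\|_\infty = 1$ and $\Delta_\tau(\cQ[\phi_n]) \to 0$.
Along a subsequence, $\phi_n$ converges uniformly to a Lipschitz function $\phi$, and $\min_{[\tau,1]} |\phi_n'|$ converges to some $r \geq 0$.
By \eqref{eq:Q-W}, $\max \cQ[\phi_n] \to r^2$, and $|\phi_n'| \to r$ uniformly on $[\tau,1]$.
Since $\phi_n'$ is continuous, we can replace $\phi_n$ by $-\phi_n$ if needed, extract again, and assume that $\phi_n' \to r$ uniformly on $[\tau,1]$.
Thus
\begin{equation} \label{eq:increment}
\phi(1) = \phi(\tau) + r(1-\tau).
\end{equation}
Define $W_n$ and $W$ from $\phi_n$ and $\phi$ by \eqref{eq:ZW}.
By \eqref{eq:Q-W},
\begin{equation} \label{eq:Wn}
|W_n'| \leq \big( \max \cQ[\phi_n] + \tfrac14 |W_n|^2 \big)^{1/2}.
\end{equation}
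Integrating over subintervals and passing to the limit gives $|W'|^2 \leq r^2 + \frac14 |W|^2$ almost everywhere.
We distinguish three cases.
\begin{itemize}
\item \emph{Case $r > 0$.}
The curve $W/r$ has length at most $\tau$.
By \eqref{eq:increment}, condition \eqref{eq:feasible} holds with $a = \phi(\tau)/r$.
This contradicts $\tau < \tau^*$.

\item \emph{Case $r = 0$ and $\phi(1) \neq 0$.}
Since $|W'| \leq \frac12 |W|$, the curve $W$ does not vanish and its argument varies by at most $\frac\tau2$.
By \eqref{eq:increment}, the angle between $W(0)$ and $W(\tau)$ is $\frac{\pi-\tau}{2} > \frac\tau2$, a contradiction.

\item \emph{Case $r = 0$ and $\phi(1) = 0$.}
Gr\"onwall's lemma gives $W = 0$.
By \eqref{eq:Wn}, $W_n \to 0$ in $\CC^1([0,\tau])$.
Since $\phi_n' \to 0$ uniformly on $[\tau,1]$ as well, we get $\|\phi_n'\|_\infty \to 0$, a contradiction. \qedhere
\end{itemize}
\end{proof}

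\begin{remark} \label{rk:linear}
One cannot replace $\Delta_\tau$ by a linear form vanishing on constants.
Indeed, $\cQ[\phi] = \Pi((\phi')^2)$ when $\phi$ is supported in a short interval.
When $\tau > 0$, this interval can be placed anywhere modulo $1$.
So the integral of $\cQ[\phi]$ against a nonzero continuous periodic weight with zero mean takes both signs.
\end{remark}

\subsection{A return profile for \texorpdfstring{$\tau > \tau^*$}{tau > tau*}}
\label{s:profile}

We look for a profile $\bphi$ with $\cQ[\bphi] = 1$, at which the differential of $\cQ$ is onto.
By \eqref{eq:Q}, this differential is
\begin{equation} \label{eq:dQ}
\frac{\mathrm{d}}{\mathrm{d}r} \cQ[\bphi + r\sigma] \Big|_{r=0} = \Pi(\alpha \sigma' + \kappa \sigma),
\end{equation}
where
\begin{equation} \label{eq:alpha}
\alpha := 2\bphi' + \bphi(\cdot-1) - \bphi(\cdot+1), \qquad \kappa := \bphi'(\cdot+1) - \bphi'(\cdot-1).
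\end{equation}
Note that $\alpha' + \kappa = 2\bphi''$.
We will control the sign of $\alpha$ through the direction of $W'$, using the open convex cone
\begin{equation}
\Gamma := \left\{ r e^{i\vartheta} \mid r > 0, \ \tfrac{3\pi}{4} < \vartheta < \tfrac{3\pi}{2} \right\}.
\end{equation}

\begin{lemma} \label{l:two}
Assume that \eqref{eq:feasible} is strict, with $\tau \leq 0.44$, and let $b := a+1-\tau$.
There are two Lipschitz curves from $ib$ to $ae^{i\tau/2}$, with velocities in a compact subset of $\Gamma$, one of length less than $\tau$ and one of length greater than $\tau$.
\end{lemma}

\begin{proof}
Let $W$ be a minimizing geodesic between the two points, with unit speed.
Its length is less than $\tau$.
A geodesic of a conformal metric $n^2 |\mathrm{d}W|^2$ has Euclidean curvature at most $|\nabla \log n|$.
Here this gives $|(\arg W')'| \leq \frac14 |\Phi(W)|$.
By \eqref{eq:Phi} and the proof of Lemma~\ref{l:ab}, $|\Phi(W)| \leq 2\tau$.
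So $\arg W'$ varies by at most $\tau^2/2 < 0.1$, and it stays within $0.1$ of the argument of the chord $ae^{i\tau/2} - ib$.
By Lemma~\ref{l:ab} and since $\tau > 0.43$, this chord has negative imaginary part, real part less than $-0.097$ and modulus at most $0.57$.
Its argument thus lies in $(\pi, \frac{3\pi}{2} - 0.17)$, and $W' \in \Gamma$.

The broken line from $ib$ to $ae^{i\tau/2}$ through the origin has length at least $\Phi(b) + \Phi(|a|) > \tau$.
Its two directions have arguments $\frac{3\pi}{2}$ and $\pi + \frac\tau2$.
Moving its vertex slightly to the left gives the second curve.
\end{proof}

\begin{proposition} \label{p:profile}
Let $\tau \in (\tau^*,0.44]$.
There are $\bphi \in \CC^\infty_c((0,1+\tau))$ and $t_1 \in (0,\tau)$ such that $\cQ[\bphi] = 1$ and
\begin{equation} \label{eq:sink}
\alpha < 0 \text{ on } [0,t_1), \qquad \alpha > 0 \text{ on } (t_1,1], \qquad \alpha'(t_1) = 0, \qquad \kappa(t_1) < 0.
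\end{equation}
\end{proposition}

\begin{proof}
Take $a$ from Proposition~\ref{p:tau} and let $b := a+1-\tau > 0$.
A curve $W = e^{it/2} Z$ has unit speed when, for some angle function $\vartheta$,
\begin{equation} \label{eq:angle}
Z' + \tfrac{i}{2} Z = \sqrt{1+|Z|^2/4} \; e^{i\vartheta(t)}.
\end{equation}
In this case $\arg W' = \vartheta + \frac t2$.
The curve $Z = i(b+t)$ solves \eqref{eq:angle} near $t = 0$, with $\vartheta \in (\frac\pi2,\pi)$.
The curve $Z = a+t-\tau$ solves \eqref{eq:angle} near $t = \tau$, with $\vartheta \in (\frac{3\pi}{2},\frac{5\pi}{2})$.
We connect these two germs.

\step{1}{The two ends}
Let $\ell > 0$ be small and let $t_1 := \tau - \ell/2$.
Extend the first angle function smoothly to $[0,2\ell]$, with values in $(\frac\pi2,\frac{3\pi}{2})$ and $\vartheta = \pi$ on $[\ell,2\ell]$.
Extend the second one smoothly to $[\tau-2\ell,\tau]$, with $\vartheta = \pi$ on $[\tau-2\ell,\tau-\ell]$ and
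\begin{equation}
\vartheta \in \left(\tfrac\pi2,\tfrac{3\pi}{2}\right) \text{ before } t_1, \qquad
\vartheta \in \left(\tfrac{3\pi}{2},\tfrac{5\pi}{2}\right) \text{ after } t_1, \qquad
\vartheta'(t_1) = 0.
\end{equation}
Solve \eqref{eq:angle} forward from $Z(0) = ib$ and backward from $Z(\tau) = a$.
We obtain unit speed curves $W_{\mathrm{in}}$ and $W_{\mathrm{out}}$ which extend the two germs.
Their velocities belong to $\Gamma$ where $\vartheta = \pi$.

\step{2}{The middle part}
Let $\mathcal{W}_\ell$ be the set of smooth curves on $[\ell,\tau-\ell]$, with velocity in $\Gamma$, which coincide with $W_{\mathrm{in}}$ near $\ell$ and with $W_{\mathrm{out}}$ near $\tau-\ell$.
This set is convex.

Take either curve of Lemma~\ref{l:two}, parametrized on $[0,\tau]$.
Mollify its velocity at scale $\ell$.
Glue the result to $W_{\mathrm{in}}'$ on $[\ell,2\ell]$ and to $W_{\mathrm{out}}'$ on $[\tau-2\ell,\tau-\ell]$ by convex combinations.
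The integral of this velocity over $[\ell,\tau-\ell]$ differs from $W_{\mathrm{out}}(\tau-\ell) - W_{\mathrm{in}}(\ell)$ by $O(\ell)$.
Correct it by adding a complex multiple, of size $O(\ell)$, of a fixed bump function supported near $\tau/2$.
For small $\ell$, this defines an element of $\mathcal{W}_\ell$, whose length tends to that of the initial curve as $\ell \to 0$.

Hence, for small $\ell$, the length takes on $\mathcal{W}_\ell$ values on both sides of $\tau-2\ell$.
By convexity of $\mathcal{W}_\ell$, it takes the value $\tau-2\ell$.
Reparametrize such a curve with unit speed on $[\ell,\tau-\ell]$.
This does not change it near the endpoints.
Together with $W_{\mathrm{in}}$ and $W_{\mathrm{out}}$, it gives a smooth solution to \eqref{eq:angle} on $[0,\tau]$.
On the middle part, $W' \in \Gamma$ and $0 \leq \frac t2 < \frac\pi4$, so $\vartheta \in (\frac\pi2,\frac{3\pi}{2})$.

\step{3}{The profile}
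Set $\bphi := \re Z$ on $[0,\tau]$, $\bphi(t) := a+t-\tau$ on $[\tau,1]$, $\bphi := \im Z(\cdot-1)$ on $[1,1+\tau]$, and $\bphi := 0$ elsewhere.
By the choice of the germs, $\bphi \in \CC^\infty_c((0,1+\tau))$.
By Lemma~\ref{l:curve}, $\cQ[\bphi] = 1$.
On $[\tau,1]$, one has $\alpha = 2$.
On $[0,\tau]$, \eqref{eq:angle} gives
\begin{equation}
\alpha = \sqrt{4+|Z|^2} \, \cos\vartheta, \qquad \kappa = \im Z' = \sqrt{1+|Z|^2/4} \, \sin\vartheta - \tfrac12 \re Z.
\end{equation}
Since $\vartheta(t_1) = \frac{3\pi}{2}$ and $\vartheta'(t_1) = 0$, this proves \eqref{eq:sink}.
\end{proof}

We attach a few objects to such a profile.
By \eqref{eq:sink} and continuity, there is a compact interval $I \subset (0,1+\tau)$ of length greater than $1$, with $t_1$ in its interior, such that $(t-t_1)\alpha(t) > 0$ on $I \setminus \{t_1\}$.
In particular, the vector field $\alpha$ points out of $I$ at both endpoints.
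We fix a smooth function $\chi$, supported in the interior of $I$, with $\Pi\chi = 1$.
Then $\int_\R \chi = 1$.

The function $\kappa + 5|\alpha'|$ is negative near $t_1$.
So there are $A, c_0 > 0$ such that
\begin{equation} \label{eq:weight}
\tilde\kappa + 5|\alpha'| \leq -2c_0 \text{ on } I, \qquad \text{where} \quad \tilde\kappa := \kappa - \alpha \frac{\varpi'}{\varpi} \quad \text{and} \quad \varpi(t) := e^{A(t-t_1)^2}.
\end{equation}

\begin{lemma} \label{l:dQ}
There is $C > 0$ with the following property.
For each smooth $1$-periodic function $h$ and each $d \in \R$, there is a $\CC^5$ profile $\sigma$, with $\sigma'$ supported in $I$, such that
\begin{equation}
\Pi(\alpha\sigma' + \kappa\sigma) = h, \qquad \int_\R \sigma' = d, \qquad \|\sigma\|_{\CC^5} \leq C \big( \|h\|_{\CC^5} + |d| \big).
\end{equation}
\end{lemma}

\begin{proof}
Subtracting $d \int_{-\infty}^t \chi$ from $\sigma$ and modifying $h$ accordingly, we can assume that $d = 0$.
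It then suffices to solve $\alpha\sigma' + \kappa\sigma = \chi h$ with $\sigma$ supported in $I$.
For $\tilde\sigma := \varpi\sigma$, this equation reads $\alpha\tilde\sigma' + \tilde\kappa\tilde\sigma = \varpi\chi h$.

Let $V(r,t)$ solve $\partial_r V = \alpha \partial_t V + \tilde\kappa V$ with $V(0,\cdot) = \varpi\chi h$.
The forward flow of $\alpha$ never enters $I$, so $V(r,\cdot)$ is supported in $I$ for all $r \geq 0$.
The function $\partial_t^j V$ solves the same equation with $\tilde\kappa + j\alpha'$ in place of $\tilde\kappa$, and with a source which is linear in the derivatives of lower order.
By \eqref{eq:weight}, Duhamel's formula and induction on $j \leq 5$,
\begin{equation}
\|\partial_t^j V(r,\cdot)\|_\infty \leq C (1+r)^j e^{-2c_0 r} \|h\|_{\CC^5}.
\end{equation}
Hence $\tilde\sigma := -\int_0^\infty V(r,\cdot) \dd r$ has the required properties.
\end{proof}

\section{Controllability above the threshold}
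\label{s:yes}

Let $T > 2+\tau^*$.
Fix $\tau \in (\tau^*,0.44]$ with $2+\tau \leq T$, and let $\bphi$, $\alpha$, $\kappa$, $I$, $\chi$ be as in Section~\ref{s:profile}.
Fix a compact interval $J \subset (0,T-1)$ whose interior contains $I$ and $\supp\bphi$.

\subsection{Introduction}

\subsubsection{A linear problem}

We look for a solution to \eqref{eq:riemann} close to $\eta\cF[\bphi]$, where $\eta > 0$ is small.
We treat $m$ as the evolution variable, as is classical in the control of one-dimensional hyperbolic systems (see e.g.\ \cite{LiRao2003}).
To avoid a loss of derivatives, we freeze the coefficient $\lambda(z_1-z_2)$ to a given function $\Lambda$ on $\Sigma$.
This leads to the operator $\cP := \cP^0 + \eta\cK$, where
\begin{equation} \label{eq:P}
\cP^0 y := \begin{pmatrix} \partial_m y_1 + \Lambda \partial_t y_1 - \eta \bphi''(\xi_1) y_1 \\ \partial_m y_2 - \Lambda \partial_t y_2 - \eta \bphi''(\xi_2) y_2 \end{pmatrix},
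\qquad
\cK y := \begin{pmatrix} \bphi''(\xi_1) y_2 \\ \bphi''(\xi_2) y_1 \end{pmatrix}.
\end{equation}

We work in the spaces $\CC^{1,\omega}$ of Appendix~\ref{s:moduli}, where $\omega$ is an arbitrary modulus, and we write $\|\cdot\|$ for their norm.
The norm of a pair is the sum of the norms of its components.
We assume that $0 < \eta \leq \varepsilon$ and that
\begin{equation} \label{eq:Lambda}
\big\| \Lambda - 1 + \eta \cE[\bphi] \big\| \leq \varepsilon\eta.
\end{equation}
The statements below hold when $\varepsilon$ is small enough.
\emph{The smallness condition on $\varepsilon$ and all the constants $C$ depend only on $T$ and on the objects fixed above.
They do not depend on $\varepsilon$, $\eta$, $\omega$ or $\Lambda$.}
Unless stated otherwise, $O(r)$ denotes a function whose $\CC^{1,\omega}$ norm is at most $Cr$.

Let $\cX$ be the space of $y \in \CC^{1,\omega}(\Sigma;\R^2)$ supported in $\Omega$.
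A \emph{source} is a triple $(f,g,d)$, where $f_j \in \CC^{1,\omega}(\Sigma)$ is supported in $\{\xi_j \in J\}$ for $j = 1,2$, $g \in \CC^{1,\omega}(\R)$ is supported in $[0,T]$, and $d \in \R$.
Its norm is
\begin{equation}
|(f,g,d)| := \|f\| + \|g\| + \eta|d|.
\end{equation}

\begin{proposition} \label{p:linear}
For each source $(f,g,d)$, there is $y \in \cX$ such that
\begin{equation}
\cP y = f, \qquad \cB y \in g + \R\chi, \qquad \cD y = d, \qquad \|y\| \leq C\eta^{-1} |(f,g,d)|.
\end{equation}
\end{proposition}

The free multiple of $\chi$ reflects the conservation of mass.
It will vanish in the nonlinear problem.

\subsubsection{Plan of the proof}

\begin{itemize}
\item \textbf{Smooth sources.}
In Section~\ref{s:smooth}, we solve the problem approximately for smooth $g$, by inverting the differential of $\cQ$.
This step loses derivatives.

\item \textbf{Rough sources.}
In Section~\ref{s:rough}, we solve the problem for $\cP^0$ exactly and without loss.
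It reduces to a difference equation, which is a discrete version of the equation of Lemma~\ref{l:dQ}.

\item \textbf{Coupling and nonlinearity.}
In Section~\ref{s:coupling}, we show that $\cK$ creates a smoother error, so that the two previous steps combine into Proposition~\ref{p:linear}.
A fixed point argument concludes in Section~\ref{s:nonlinear}.
\end{itemize}

\subsection{Smooth sources}
\label{s:smooth}

\begin{lemma} \label{l:smooth}
Let $g \in \CC^\infty(\R)$ be supported in $J + [0,1]$ and let $d \in \R$, with $\|g\|_{\CC^4} + \eta|d| \leq 1$.
There is $y \in \cX$ such that $(\cP y)_j$ is supported in $\{\xi_j \in J\}$ and
\begin{equation}
\|\cP y\| \leq C\varepsilon, \qquad \cB y \in g + \R\chi, \qquad |\cD y - d| \leq C, \qquad \|y\| \leq C\eta^{-1}.
\end{equation}
\end{lemma}

\begin{proof}
The function $g_0 := g - \chi \int_\R g$ has zero integral.
So $\Pi g_0 = h'$, where $h$ is $1$-periodic and $\|h\|_{\CC^5} \leq C$.
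Let $\sigma$ be given by Lemma~\ref{l:dQ} for $h$ and $\eta d/2$, and let $\dot\cS := \frac{\mathrm{d}}{\mathrm{d}r} \cS[\bphi + r\sigma] |_{r=0}$.
By \eqref{eq:S-bord} and \eqref{eq:dQ}, $\Pi\cB\dot\cS = h'$.
So Lemma~\ref{l:free} applies to $g_0 - \cB\dot\cS$ and provides a function $k$.
Set
\begin{equation}
y := \eta^{-1} \cF[\sigma] + \hat y, \qquad \hat y := \dot\cS + (0,k(\xi_2)).
\end{equation}
Then $y_j$ is supported in $\{\xi_j \in J\}$, hence so is $(\cP y)_j$.
Moreover $\|\hat y\|_{\CC^3} \leq C$, $\cB y = g_0$ and $\cD y = d + \cD\hat y$.

It remains to estimate $\cP y$.
Its first component is the sum of the three terms
\begin{align*}
(\partial_m + \partial_t) y_1 & = \cE[\bphi] \, \sigma''(\xi_1) + \cE[\sigma] \, \bphi''(\xi_1), \\
(\Lambda - 1) \partial_t y_1 & = - \cE[\bphi] \, \sigma''(\xi_1) + O(\varepsilon), \\
-\eta \bphi''(\xi_1) (y_1 - y_2) & = - \cE[\sigma] \, \bphi''(\xi_1) + O(\eta),
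\end{align*}
where we used \eqref{eq:S-pde} and \eqref{eq:Lambda}.
This sum is $O(\varepsilon)$.
The second component is treated in the same way.
\end{proof}

\subsection{Rough sources}
\label{s:rough}

We use the characteristics $\gamma_\pm$ and the formula of Lemma~\ref{l:transport}.
For a solution to $\cP^0 y = 0$, the trace $y_j(\cdot,1)$ is obtained from $y_j(\cdot,0)$ by an operator of the form
\begin{equation}
U_j a = \rho_j \cdot (a \circ \theta_j), \qquad \text{where} \quad \theta_1 := \gamma_+(0;\cdot,1), \quad \theta_2 := \gamma_-(0;\cdot,1).
\end{equation}
These operators and their inverses are bounded on $\CC^{1,\omega}(\R)$ by a constant $C$.

\begin{lemma} \label{l:U}
One has $U_2 U_1 a = \rho \cdot (a \circ \psi)$, where
\begin{equation}
\psi(t) = t + \eta\alpha(t) + O(\varepsilon\eta), \qquad \rho = 1 + \eta(\alpha' + \kappa) + O(\varepsilon\eta).
\end{equation}
\end{lemma}

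\begin{proof}
By Lemma~\ref{l:transport}, $\gamma_\pm(m;t,1) = t \pm (m-1) + O(\eta)$.
From the definition of $\cE$,
\begin{equation}
\int_0^1 \cE[\bphi](t-1+m,m) \dd m = \tfrac12 \alpha(t-1), \qquad \int_0^1 \cE[\bphi](t+1-m,m) \dd m = -\tfrac12 \alpha(t).
\end{equation}
We insert \eqref{eq:Lambda} in the identity $\gamma_\pm(0;t,1) = t \mp \int_0^1 \Lambda(\gamma_\pm(m;t,1),m) \dd m$.
Since $\cE[\bphi]$ is smooth and $\eta \leq \varepsilon$, we get
\begin{equation}
\theta_1(t) = t - 1 + \tfrac\eta2 \alpha(t-1) + O(\varepsilon\eta), \qquad \theta_2(t) = t + 1 + \tfrac\eta2 \alpha(t) + O(\varepsilon\eta).
\end{equation}
Likewise, \eqref{eq:duhamel} gives $\rho_1 = 1 + \eta\bphi''(\cdot-1) + O(\eta^2)$ and $\rho_2 = 1 + \eta\bphi'' + O(\eta^2)$.
We conclude with $\psi = \theta_1 \circ \theta_2$, $\rho = \rho_2 \cdot (\rho_1 \circ \theta_2)$ and $2\bphi'' = \alpha' + \kappa$.
\end{proof}

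\begin{lemma} \label{l:difference}
For each $g \in \CC^{1,\omega}(\R)$ supported in $I$, there is $a \in \CC^{1,\omega}(\R)$ supported in $I$ such that $(U_2U_1 - 1) a = g$ and $\|a\| \leq C\eta^{-1}\|g\|$.
\end{lemma}

\begin{proof}
The map $\psi$ is increasing, and it moves both endpoints of $I$ outwards.
So $U_2U_1$ preserves the space of functions supported in $I$.
On this space, we conjugate it by the weight $\varpi$ of \eqref{eq:weight}.
We obtain the operator $a \mapsto b := \tilde\rho \cdot (a \circ \psi)$, where, on $I$,
\begin{equation}
\tilde\rho := \frac{\rho\,\varpi}{\varpi \circ \psi} = 1 + \eta(\alpha' + \tilde\kappa) + O(\varepsilon\eta).
\end{equation}
By Lemma~\ref{l:U} and \eqref{eq:weight}, the function $q := 1 + \eta|\alpha'| + C\varepsilon\eta$ satisfies, for $t, t' \in I$ and $r := |t-t'|$,
\begin{equation}
\psi'(t) \leq q(t), \qquad |\psi(t) - \psi(t')| \leq q(t)(1 + C\eta r) r, \qquad \tilde\rho(t) q(t)^2 \leq 1 - c_0\eta.
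\end{equation}
Since $b' = \tilde\rho\,\psi' \cdot (a' \circ \psi) + \tilde\rho' \cdot (a \circ \psi)$, we first get
\begin{equation} \label{eq:contr-1}
\|b\|_\infty \leq (1-c_0\eta) \|a\|_\infty, \qquad \|b'\|_\infty \leq (1-c_0\eta) \|a'\|_\infty + C\eta\|a\|_\infty.
\end{equation}
To estimate $[b']_\omega$, it suffices to consider $t, t' \in I$.
Let $G := |a'(\psi(t)) - a'(\psi(t'))|$.
By \eqref{eq:concave}, $G \leq q(t)(1 + C\eta r) [a']_\omega \, \omega(r)$.
Therefore
\begin{equation}
G \leq q(t) [a']_\omega \, \omega(r) + C\eta r G \leq \big( q(t) [a']_\omega + C\eta\|a'\|_\infty \big) \omega(r),
\end{equation}
where we used $G \leq 2\|a'\|_\infty$ and $r \leq C\omega(r)$.
Since $\tilde\rho\,\psi' - 1$ and $\tilde\rho'$ have $\CC^{0,\omega}$ norm at most $C\eta$ on $I$, it follows that
\begin{equation} \label{eq:contr-2}
[b']_\omega \leq (1-c_0\eta) [a']_\omega + C\eta \big( \|a\|_\infty + \|a'\|_\infty \big).
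\end{equation}
Consider the equivalent norm $\|a\|_\infty + \nu\|a'\|_\infty + \nu^2 [a']_\omega$, with $\nu > 0$ a small constant.
By \eqref{eq:contr-1} and \eqref{eq:contr-2}, the conjugated operator has norm at most $1 - c_0\eta/2$.
The Neumann series gives the result.
\end{proof}

\begin{lemma} \label{l:rough}
For each source $(f,g,0)$, there is $y \in \cX$ such that $\cP^0 y = f$, $\cB y = g$ and $\|y\| \leq C\eta^{-1}(\|f\| + \|g\|)$.
\end{lemma}

\begin{proof}
The solution to $\cP^0 y = f$ with $y(\cdot,0) = 0$ has norm at most $C\|f\|$.
On the support of its $j$-th component, $\xi_j$ is within $C\eta$ of $J$.
So this solution belongs to $\cX$.
Subtracting it, we can assume that $f = 0$.

We first move $g$ into $I$.
Write $g$ as the finite sum of the functions $g_n := \chi(\cdot-n) g$.
The operator $U_2$ shifts supports by $-1$, up to an error $C\eta$.
So $U_2^n g_n$ is supported in $I$.
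Moreover $g_n - U_2^n g_n = (U_2-1) k_n$, where
\begin{equation}
k_n := -\sum_{0 \leq j < n} U_2^j g_n \quad \text{if } n \geq 0, \qquad k_n := \sum_{n \leq j < 0} U_2^j g_n \quad \text{if } n < 0.
\end{equation}
The orbits of $\theta_2$ are monotone.
Hence $U_2^j g_n$ is supported in $[0,T]$ for all $j$ between $0$ and $n$, both included.
So $k := \sum k_n$ and $U_2 k$ are supported in $[0,T]$.

Let $a$ be given by Lemma~\ref{l:difference} for the right-hand side $\sum U_2^n g_n$.
Let $y$ solve $\cP^0 y = 0$ with $y(\cdot,0) = (a, U_1 a + k)$.
Then
\begin{equation}
\cB y = (U_1-1) a + (U_2-1)(U_1 a + k) = (U_2U_1 - 1) a + (U_2-1) k = g.
\end{equation}
The traces of $y$ at $m = 0$ and $m = 1$ are supported in $[0,T]$, and $t$ is monotone along the characteristics.
Thus $y \in \cX$.
The bound follows from Lemma~\ref{l:transport}.
\end{proof}

\subsection{Proof of the linear controllability result}
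\label{s:coupling}

\begin{proof}[Proof of Proposition~\ref{p:linear}]
Let $(f,g,d)$ be a source of norm $1$.
We construct $y \in \cX$ and $\beta \in \R$ such that $\|y\| \leq C\eta^{-1}$ and $(\cP y - f, \cB y - g - \beta\chi, \cD y - d)$ is a source of norm at most $\frac12$.
The proposition follows by iterating and summing the resulting geometric series.

\step{1}{Removing the coupling}
Let $y^a$ be given by Lemma~\ref{l:rough} for $(f,g,0)$, and let $V := \eta y^a$.
Then $\|V\| \leq C$ and $\cP^0 V = \eta f$.
Let $y^b$ solve $\cP^0 y^b = -\cK V$ with $y^b(\cdot,0) = 0$.
As above, $y^b \in \cX$ and $\|y^b\| \leq C$.
Moreover,
\begin{equation} \label{eq:Pab}
\cP(y^a + y^b) = f + \eta\cK y^b = f + O(\eta).
\end{equation}

\step{2}{The new boundary error is smoother}
Write $\gamma := \gamma_+(m;t,1) = t - 1 + m + O(\eta)$.
By \eqref{eq:duhamel},
\begin{equation}
y^b_1(t,1) = -\bphi''(t-1) G(t) + O(\eta), \qquad \text{where} \quad G(t) := \int_0^1 V_2(\gamma,m) \dd m.
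\end{equation}
The equation satisfied by $V_2$ gives $\frac{\mathrm{d}}{\mathrm{d}m} V_2(\gamma,m) = 2(\Lambda\partial_t V_2)(\gamma,m) + O(\eta)$.
Both $\Lambda - 1$ and $\partial_t\gamma - 1$ have $\CC^{0,\omega}$ norm at most $C\eta$.
So, up to an error of $\CC^{0,\omega}$ norm at most $C\eta$, the derivative $G'$ is equal to
\begin{equation}
\frac12 \int_0^1 \frac{\mathrm{d}}{\mathrm{d}m} V_2(\gamma,m) \dd m = \frac12 \big( V_2(t,1) - V_2(\theta_1(t),0) \big).
\end{equation}
This function is bounded in $\CC^{1,\omega}$.
Hence, on $[0,T]$, $G$ is the sum of a function bounded in $\CC^{2,\omega}$ and of a term $O(\eta)$.
The same argument applies to $y^b_2(t,1)$, with $\gamma_-$, $V_1$ and the factor $\bphi''(t)$.
We conclude that
\begin{equation} \label{eq:Bb}
\cB y^b = g^\sharp + O(\eta), \qquad \|g^\sharp\|_{2,\omega} \leq C, \qquad \supp g^\sharp \subset \supp\bphi + \{0,1\}.
\end{equation}

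\step{3}{Removing the smooth error}
Mollify $g^\sharp$ at a small scale, which depends only on $J$, $\bphi$ and the constant in \eqref{eq:Bb}.
By \eqref{eq:mollify}, we obtain a smooth function $g^\flat$, supported in $J + [0,1]$, with $\|g^\sharp - g^\flat\| \leq \frac14$ and $\|g^\flat\|_{\CC^4} \leq C$.
The number $d' := d - \cD(y^a + y^b)$ satisfies $\eta|d'| \leq C$.
Let $y^c$ be given, by homogeneity, by Lemma~\ref{l:smooth} for $(-g^\flat,d')$.
Set $y := y^a + y^b + y^c$.
By \eqref{eq:Pab} and \eqref{eq:Bb}, for some $\beta \in \R$,
\begin{equation}
\|\cP y - f\| + \|\cB y - g - \beta\chi\| + \eta|\cD y - d| \leq \tfrac14 + C\varepsilon \leq \tfrac12.
\end{equation}
The support conditions hold because $y \in \cX$ and $\cP y - f = \eta\cK y^b + \cP y^c$.
\end{proof}

\subsection{Proof of the nonlinear controllability result}
\label{s:nonlinear}

We use a set-valued fixed point theorem, as in \cite{FPZ1995}.
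This spares us a continuous choice of the solution to the linear problem.

\begin{proof}[Proof of Theorem~\ref{thm:yes}]
Fix $\varepsilon \in (0,1]$ such that Proposition~\ref{p:linear} holds.
Let $\delta := |Y^0| + |Y^T|$, which we can assume to be positive.
Set $\eta := M\sqrt\delta$, where $M$ is a large constant chosen in Step~3.
Once $M$ is fixed, we take $\delta_0$ so small that $\eta$ is small compared with $\varepsilon$.

Let $D^0, D^T$ be the positions of the tank in the two states, and let $z^0, z^T \in \CC^1([0,1];\R^2)$ be their Riemann invariants.
By Lemma~\ref{l:modulus}, there is a modulus $\omega$ such that $\|z^0\| + \|z^T\| \leq C\delta$.

\step{1}{The reference motion}
Since $\cQ[\bphi]$ is constant, \eqref{eq:S-bord} and Lemma~\ref{l:free} provide a smooth function $\bar k$, supported in $J$, such that
\begin{equation}
\bar z := \eta\cF[\bphi] + \eta^2 \big( \cS[\bphi] + (0,\bar k(\xi_2)) \big)
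\end{equation}
satisfies $\cB\bar z = 0$.
The component $\bar z_j$ is supported in $\{\xi_j \in J\}$, so $\bar z$ vanishes at $t = 0$ and $t = T$.
Since $\int_\R \bphi' = 0$, the number $d := \frac32(D^T - D^0) - \cD\bar z$ satisfies $|d| \leq C(\delta + \eta^2)$.

\step{2}{A set-valued map}
Let $K$ be the set of $y \in \CC^{1,\omega}(\Sigma;\R^2)$, supported in $[-4,T+4] \times [0,1]$, such that
\begin{equation}
y(0,\cdot) = z^0, \qquad y(T,\cdot) = z^T, \qquad \|y\| \leq \varepsilon\eta/2.
\end{equation}
This set is convex, and it is compact in $\CC^1$ by Ascoli's theorem.
For small $\delta$ it is not empty, as one sees by multiplying $z^0$ and $z^T$ by cutoff functions of $t$.

Given $\tilde y \in K$, let $\tilde e := \tilde y_1 - \tilde y_2$ and $\Lambda := \lambda(\bar z_1 - \bar z_2 + \tilde e)$.
Set
\begin{equation} \label{eq:f}
f_1 := -\partial_m \bar z_1 - \Lambda\partial_t \bar z_1 - \eta\bphi''(\xi_1) \tilde e, \qquad
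f_2 := -\partial_m \bar z_2 + \Lambda\partial_t \bar z_2 + \eta\bphi''(\xi_2) \tilde e.
\end{equation}
One has $\Lambda = 1 - \eta\cE[\bphi] - \tilde e + O(\eta^2)$.
So \eqref{eq:Lambda} holds and, by \eqref{eq:S-pde}, $f = O(\eta^3)$.
Moreover $f_j$ is supported in $\{\xi_j \in J\}$.
With $\cP$ defined from this $\Lambda$, let
\begin{equation}
F(\tilde y) := \big\{ y \in K \mid \cP y = f, \ \cB y \in \R\chi \text{ on } [0,T], \ \cD y = d \big\}.
\end{equation}
These sets are convex, and the graph of $F$ is closed for the $\CC^1$ topology.

\step{3}{The set $F(\tilde y)$ is not empty}
By Lemma~\ref{l:transport}, the maps $m \mapsto \gamma_+(0;0,m)$ and $m \mapsto \gamma_+(0;T,m)$ are diffeomorphisms onto two intervals close to $[-1,0]$ and $[T-1,T]$.
Their inverses are bounded in $\CC^{1,\omega}$.
Transfer $z^0_1$ and $z^T_1$ to these intervals, extend them by affine functions and cut them off.
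We obtain a function $a$, supported in $[-2,T+2]$, such that $y^*_1(t,m) := a(\gamma_+(0;t,m))$ equals $z^0_1$ at $t = 0$ and $z^T_1$ at $t = T$.
Define $y^*_2$ in the same way with $\gamma_-$.
Then $y^*$ is supported in $[-4,T+4] \times [0,1]$, $\|y^*\| \leq C\delta$ and
\begin{equation} \label{eq:ystar}
\partial_m y^*_1 + \Lambda\partial_t y^*_1 = 0, \qquad \partial_m y^*_2 - \Lambda\partial_t y^*_2 = 0.
\end{equation}
Thus $\cP y^*$ only contains terms of order zero.
It is $O(\delta)$, and $(\cP y^*)_j$ is supported in $\{\xi_j \in J\}$.

By \eqref{eq:ystar}, $\partial_t(y^*_1 + y^*_2) = -\partial_m(y^*_1 - y^*_2)/\Lambda$.
Since $\tilde y \in K$, we have $\Lambda(0,\cdot) = \lambda(z^0_1 - z^0_2)$, and likewise at $t = T$.
By \eqref{eq:compat}, $\cB y^*$ and its derivative vanish at $0$ and $T$.
So the function $g := -\mathbf{1}_{[0,T]} \cB y^*$ is $O(\delta)$ on $\R$.

Therefore $(f - \cP y^*, g, d - \cD y^*)$ is a source, of norm at most $C(\eta^3 + \delta)$.
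Add to $y^*$ the corresponding solution given by Proposition~\ref{p:linear}.
The sum $y$ satisfies
\begin{equation}
\|y\| \leq C \big( \eta^2 + \delta/\eta \big) = C \big( \eta + M^{-2} \big) \eta \leq \varepsilon\eta/2,
\end{equation}
provided that $M$ is large and $\delta_0$ is small.
Hence $y \in F(\tilde y)$.

\step{4}{Conclusion}
By Theorem~\ref{thm:kakutani}, there is $y \in F(y)$.
By \eqref{eq:P} and \eqref{eq:f}, $z := \bar z + y$ is a $\CC^1$ solution to \eqref{eq:riemann}.
It equals $z^0$ at $t = 0$ and $z^T$ at $t = T$, and $\cB z = \beta\chi$ on $[0,T]$ for some $\beta \in \R$.
Let $w$ be the associated solution to \eqref{eq:wave} with $w(0,0) = D^0$.

At $t = 0$ and $t = T$, the functions $w_m$ and $w_t$ are those of $Y^0$ and $Y^T$.
In particular, $\int_0^1 w_m \dd m$ vanishes at these two times.
By \eqref{eq:BD}, $\beta = \int_0^T \cB z = 0$.
So $\int_0^1 w_m \dd m$ vanishes on all of $[0,T]$, which is \eqref{eq:walls}.
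By \eqref{eq:BD} and the choice of $d$, $w(T,0) = D^T$.
Finally, $\|w\|_{\CC^2(\Omega)} \leq C\eta = CM\sqrt\delta$, and Lemma~\ref{l:lagr} gives the required trajectory.
\end{proof}

\section{Obstruction below the threshold}
\label{s:no}

\subsection{Introduction}

Let $w \in \CC^2(\Omega)$ solve \eqref{eq:wave} and \eqref{eq:walls}, with $w = w_t = 0$ at $t = 0$ and $\|w\|_{\CC^2(\Omega)} \leq \varepsilon \leq \frac12$.
We measure the motion and its final state by
\begin{equation}
\mu := \|w_t\|_{L^\infty(\Omega)} + \|w_m\|_{L^\infty(\Omega)}, \qquad \nu := \|w(T,\cdot)\|_{\CC^1} + \|w_t(T,\cdot)\|_{\CC^0}.
\end{equation}
In this section, $O(r)$ denotes a function whose uniform norm is at most $Cr$, where $C$ depends only on $T$.
Note that $\nu \leq C\mu$ and $\mu \leq C\varepsilon$.

We follow the scheme of \cite[Section 4]{BM2026}, where an obstruction takes the form of a \emph{drift}: some function of the final state dominates a norm of the motion, up to terms of higher order in that state.
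There are three ingredients.
\begin{itemize}
\item \textbf{An exact formula.}
The final state determines, up to a constant, a periodic function $\Psi$ which is at least quadratic in $w$ (Section~\ref{s:Psi}).

\item \textbf{A closed-loop estimate.}
When $\nu$ is small compared with $\mu$, the motion is close to the one generated by a profile $\phi$ supported in $[0,T-1]$.
Then $\Psi$ is close to $\cQ[\phi]$, up to a constant (Section~\ref{s:closed}).

\item \textbf{The coercivity inequality} of Proposition~\ref{p:coercive}, which absorbs the errors (Section~\ref{s:drift}).
\end{itemize}

\subsection{An exact formula for the uncontrollable modes}
\label{s:Psi}

Equation \eqref{eq:wave} can be written as
\begin{equation} \label{eq:N}
w_{tt} - w_{mm} = \partial_m N(w_m), \qquad N(e) := \tfrac12 - \tfrac12 (1+e)^{-2} - e = -\tfrac32 e^2 + O(|e|^3).
\end{equation}
We define
\begin{align}
\label{eq:Pdef}
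P(t,m) & := w_t(t,m) - w_t(t,1-m) - w_m(t,m) - w_m(t,1-m), \\
R(t,m) & := N(w_m(t,m)) + N(w_m(t,1-m)).
\end{align}
By \eqref{eq:walls}, each of these functions takes the same values at $m = 0$ and $m = 1$.
We extend them to continuous, piecewise $\CC^1$ functions which are $1$-periodic in $m$.
For $\xi \in \R$, we set
\begin{equation}
\Psi(\xi) := -\frac13 \int_0^T R(t,t-\xi) \dd t.
\end{equation}

\begin{lemma} \label{l:Psi}
The function $\Psi$ is $1$-periodic, $\Psi = O(\mu^2)$ and $\Psi'(\xi) = \frac13 P(T,T-\xi)$.
\end{lemma}

\begin{proof}
The first two claims are clear.
By \eqref{eq:N}, $(\partial_t + \partial_m) P = \partial_m R$ for $m \notin \Z$.
We integrate this identity along the line $m = t-\xi$.
Since $P$ is continuous and vanishes at $t = 0$, we get $P(T,T-\xi) = \int_0^T (\partial_m R)(t,t-\xi) \dd t = 3\Psi'(\xi)$.
\end{proof}

\subsection{A closed-loop estimate}
\label{s:closed}

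\begin{lemma} \label{l:closed}
Let $T > 1$ and $r := \varepsilon\mu + \nu$.
There is a profile $\phi$, supported in $[0,T-1]$, such that
\begin{equation} \label{eq:closed}
\mu \leq 4\|\phi'\|_\infty + Cr \qquad \text{and} \qquad \Psi = \cQ[\phi] + \int_\R (\phi')^2 + O(r\mu).
\end{equation}
\end{lemma}

\begin{proof}
Let $p_1 := \frac12(w_t - w_m)$ and $p_2 := \frac12(w_t + w_m)$.
Set $a_1(t) := p_1(t,0)$ and $a_2(t) := p_2(t,1)$, and extend these functions by zero to $t < 0$.

\step{1}{Construction of the profile}
By \eqref{eq:N},
\begin{equation}
(\partial_t + \partial_m) p_1 = (\partial_t - \partial_m) p_2 = \tfrac12 N'(w_m) w_{mm} = O(\varepsilon\mu).
\end{equation}
Hence $p_j = a_j(\xi_j) + O(r)$ on $\Omega$.
By \eqref{eq:walls}, $p_1 + p_2$ has the same trace on both walls, so $(a_1 - a_2)(t) = (a_1 - a_2)(t-1) + O(r)$.
It follows that $a_2 = a_1 + O(r)$.

Evaluating $p_1$ at $t = T$ shows that $a_1 = O(r)$ on $[T-1,T]$.
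Then
\begin{equation}
w(T,0) = \int_0^T \big( a_1(t) + a_1(t-1) \big) \dd t + O(r) = 2\int_0^{T-1} a_1 + O(r).
\end{equation}
So $a_1(0) = 0$, while $a_1(T-1)$ and $\int_0^{T-1} a_1$ are $O(r)$.
On $[0,T-1]$, we can therefore subtract from $a_1$ a quadratic polynomial of size $O(r)$ so that the difference vanishes at both endpoints and has zero integral.
Extended by zero, this difference is the derivative of a profile $\phi$ supported in $[0,T-1]$.
We obtain
\begin{equation} \label{eq:approx}
w_t = \phi'(\xi_1) + \phi'(\xi_2) + O(r), \qquad w_m = -\cE[\phi] + O(r).
\end{equation}
This gives the first estimate of \eqref{eq:closed}.

\step{2}{Computation of $\Psi$}
The function $\cE[\phi]^2$ is invariant under $m \mapsto 1-m$, and it is supported in $\Omega$.
Since $r \leq C\mu$ and $\mu^2 \leq Cr$, \eqref{eq:N} and \eqref{eq:approx} give $R = -3\cE[\phi]^2 + O(r\mu)$ on $\Omega$.
Writing $t = \xi + n + m$, we get
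\begin{equation}
\Psi(\xi) = \sum_{n \in \Z} \int_0^1 \big( \phi'(\xi+n) - \phi'(\xi+n+2m-1) \big)^2 \dd m + O(r\mu).
\end{equation}
With $x := \xi + n$, the $n$-th term of the sum is
\begin{equation}
\phi'(x)^2 - \phi'(x) \big( \phi(x+1) - \phi(x-1) \big) + \frac12 \int_{x-1}^{x+1} (\phi')^2.
\end{equation}
Summing over $n$ proves the second estimate of \eqref{eq:closed}.
\end{proof}

\subsection{Proof of the obstruction}
\label{s:drift}

Theorem~\ref{thm:no} follows from the next estimate.
By Lemma~\ref{l:Psi}, its left-hand side depends only on the final state.

\begin{proposition} \label{p:drift}
Let $T = 2+\tau$ with $0 < \tau < \tau^*$.
There are $c, C > 0$ such that, if $\varepsilon$ is small enough,
\begin{equation} \label{eq:drift}
\Delta_\tau(\Psi) \geq c\mu^2 - C\nu^2.
\end{equation}
\end{proposition}

\begin{proof}
By Lemma~\ref{l:closed}, Proposition~\ref{p:coercive} and the bound $r \leq C\mu$, there are $c_1, c_2 > 0$ such that
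\begin{equation}
\Delta_\tau(\Psi) \geq c_1\|\phi'\|_\infty^2 - Cr\mu \geq c_2\mu^2 - C(\varepsilon\mu + \nu)\mu.
\end{equation}
We conclude by taking $\varepsilon$ small and using Young's inequality.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:no}]
A trajectory which starts from the equilibrium can be preceded by a period of rest.
So we can assume that $T = 2+\tau$ with $0 < \tau < \tau^*$.
Let $h \leq 0$ be a smooth, nonzero, $1$-periodic function which vanishes on $[\tau,1]$.
For large integers $k$, consider
\begin{equation} \label{eq:target}
w^0(m) := \frac{h(T-m) - h(T+m)}{k}, \qquad w^1(m) := \frac{h'(T-m) - h'(T+m)}{k}.
\end{equation}
The functions $w^0$, $w^1$ and $w^0_{mm}$ vanish at $m = 0$ and $m = 1$.
By Lemma~\ref{l:lagr}, these pairs define smooth states with $s = D = 0$, which converge to the equilibrium in $\CC^\infty$.

Let $\varepsilon$ be as in Proposition~\ref{p:drift}.
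Assume that a solution $w$ with zero initial data and $\|w\|_{\CC^2(\Omega)} \leq \varepsilon$ reaches \eqref{eq:target} at time $T$.
By \eqref{eq:Pdef}, $P(T,m) = \frac4k h'(T-m)$.
By Lemma~\ref{l:Psi}, $\Psi - \frac{4}{3k} h$ is constant.
This has two consequences, in which the constants also depend on $h$.
First, since $h$ is not constant and $\Psi = O(\mu^2)$,
\begin{equation} \label{eq:lower}
\frac1k \leq C\mu^2.
\end{equation}
Second, $\Delta_\tau(\Psi) = 0$, so \eqref{eq:drift} gives $\mu^2 \leq C\nu^2 \leq C/k^2$.
These estimates are incompatible for all large $k$.
The theorem follows from Lemma~\ref{l:lagr}.
\end{proof}

\begin{remark} \label{rk:exponent}
Estimate \eqref{eq:lower} only uses Lemma~\ref{l:Psi}, which holds for every $T > 0$.
The states \eqref{eq:target} have size $O(1/k)$, and any trajectory on $[0,T]$ which reaches them from the equilibrium has size at least $c/\sqrt{k}$.
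Hence the exponent $1/2$ in Theorem~\ref{thm:yes} is optimal.
\end{remark}

\appendix

\section{Some standard tools}
\label{s:app}

\subsection{Spaces associated with a modulus of continuity}
\label{s:moduli}

A \emph{modulus} is a continuous, concave, nondecreasing function $\omega : [0,\infty) \to [0,\infty)$ with $\omega(0) = 0$ and $\omega(1) = 1$.
By concavity,
\begin{equation} \label{eq:concave}
\omega(r) \geq \min\{r,1\} \qquad \text{and} \qquad \omega(qr) \leq q\,\omega(r) \quad \text{for } q \geq 1.
\end{equation}
On a closed convex domain, $\CC^{k,\omega}$ is the Banach space with norm
\begin{equation}
\|f\|_{k,\omega} := \|f\|_{\CC^k} + [\nabla^k f]_\omega, \qquad \text{where} \quad [f]_\omega := \sup_{x \neq x'} \frac{|f(x) - f(x')|}{\omega(|x-x'|)}.
\end{equation}
The following facts are consequences of \eqref{eq:concave} and the chain rule.
Their constants do not depend on $\omega$.
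\begin{itemize}
\item The space $\CC^{k,\omega}$ is an algebra, and $\|f\|_{k,\omega} \leq C\|f\|_{\CC^{k+1}}$.
\item Composition with a map $\psi$ is bounded on $\CC^{0,\omega}$ and on $\CC^{1,\omega}$, in terms of $\|\nabla\psi\|_{0,\omega}$.
\item If $f$ is smooth with bounded derivatives, and if $\|\nabla\psi\|_{0,\omega}$ and $\|\psi - \tilde\psi\|_{1,\omega}$ are bounded, then $\|f \circ \psi - f \circ \tilde\psi\|_{1,\omega} \leq C\|\psi - \tilde\psi\|_{1,\omega}$.
\end{itemize}
Finally, let $f_r$ be the convolution of $f \in \CC^{2,\omega}(\R)$ with a probability density supported in $[-r,r]$.
Since $f(\cdot + x) - f = \int_0^x f'(\cdot + x') \dd x'$, one has
\begin{equation} \label{eq:mollify}
\|f - f_r\|_{1,\omega} \leq r\|f\|_{2,\omega}.
\end{equation}

\begin{lemma} \label{l:modulus}
For each $f \in \CC^1([0,1];\R^n)$, there is a modulus $\omega$ such that $[f']_\omega \leq 2\|f'\|_\infty$.
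\end{lemma}

\begin{proof}
We can assume that $\|f'\|_\infty = \frac12$.
Let $\omega_0$ be the least concave majorant of the modulus of continuity of $f'$.
It is nondecreasing and bounded by $1$.
By uniform continuity, it tends to $0$ at $0$.
Take $\omega(r) := \omega_0(r) + (1 - \omega_0(1)) r$.
\end{proof}

\subsection{Linear transport equations}

\begin{lemma} \label{l:transport}
Let $\eta \in (0,1]$ and $\Lambda, p \in \CC^{1,\omega}(\Sigma)$, with $\|\Lambda - 1\|_{1,\omega} + \|p\|_{1,\omega} \leq C_0\eta$.
For $(t,m) \in \Sigma$, let $m' \mapsto \gamma_\pm(m';t,m)$ solve $\partial_{m'}\gamma_\pm = \pm\Lambda(\gamma_\pm,m')$ with $\gamma_\pm(m;t,m) = t$, and let
\begin{equation}
E_\pm(m';t,m) := \exp \int_{m'}^m p(\gamma_\pm(m'';t,m),m'') \dd m''.
\end{equation}
Then $\gamma_\pm - t \mp (m'-m)$ and $E_\pm - 1$ have norm at most $C\eta$ in $\CC^{1,\omega}([0,1] \times \Sigma)$.

For $a \in \CC^{1,\omega}(\R)$ and $f \in \CC^{1,\omega}(\Sigma)$, the solution to $\partial_m y \pm \Lambda\partial_t y - py = f$ with $y(\cdot,0) = a$ is
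\begin{equation} \label{eq:duhamel}
y(t,m) = E_\pm(0;t,m) \, a(\gamma_\pm(0;t,m)) + \int_0^m E_\pm(m';t,m) \, f(\gamma_\pm(m';t,m),m') \dd m',
\end{equation}
and $\|y\|_{1,\omega} \leq C(\|a\|_{1,\omega} + \|f\|_{1,\omega})$.
The constant $C$ depends only on $C_0$.
\end{lemma}

\begin{proof}
The uniform bound on $\gamma_\pm - t \mp (m'-m)$ follows from the differential equation.
The flow is $\CC^1$, with $\partial_{m'}\gamma_\pm = \pm\Lambda(\gamma_\pm,m')$ and
\begin{equation}
\partial_t\gamma_\pm = \exp \left( \pm \int_m^{m'} (\partial_t\Lambda)(\gamma_\pm(m'';t,m),m'') \dd m'' \right), \qquad \partial_m\gamma_\pm = \mp\Lambda(t,m) \, \partial_t\gamma_\pm.
\end{equation}
So $\gamma_\pm$ is Lipschitz.
By \eqref{eq:concave}, the same formulas then show that its three partial derivatives differ from $\pm1$, $1$ and $\mp1$ by at most $C\eta$ in $\CC^{0,\omega}$.
Formula \eqref{eq:duhamel} is the method of characteristics.
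The bounds on $E_\pm$ and $y$ follow from Appendix~\ref{s:moduli}.
\end{proof}

\subsection{A fixed point theorem}

\begin{theorem}[Kakutani--Fan--Glicksberg \cite{Fan1952,Glicksberg1952}] \label{thm:kakutani}
Let $K$ be a nonempty compact convex subset of a Banach space.
Let $F$ assign to each point of $K$ a nonempty convex subset of $K$, and assume that the graph of $F$ is closed.
Then there is $y \in K$ such that $y \in F(y)$.
\end{theorem}

\begin{thebibliography}{99}

\bibitem{BM2026}
K.~Beauchard and F.~Marbach.
Some quartic control results for scalar-input systems.
arXiv:2608.28582, 2026.

\bibitem{BeauchardMorancey2014}
K.~Beauchard and M.~Morancey.
Local controllability of 1D Schr\"odinger equations with bilinear control and minimal time.
\emph{Math. Control Relat. Fields}, 4(2):125--160, 2014.

\bibitem{Coron2002}
J.-M.~Coron.
Local controllability of a 1-D tank containing a fluid modeled by the shallow water equations.
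\emph{ESAIM Control Optim. Calc. Var.}, 8:513--554, 2002.

\bibitem{Coron2006}
J.-M.~Coron.
On the small-time local controllability of a quantum particle in a moving one-dimensional infinite square potential well.
\emph{C. R. Math. Acad. Sci. Paris}, 342(2):103--108, 2006.

\bibitem{Coron2007}
J.-M.~Coron.
\emph{Control and nonlinearity}.
Mathematical Surveys and Monographs 136, American Mathematical Society, 2007.

\bibitem{Coron2007_Open}
J.-M.~Coron.
Some open problems on the control of nonlinear partial differential equations.
In \emph{Perspectives in nonlinear partial differential equations}, Contemp. Math. 446, pages 215--243. American Mathematical Society, 2007.

\bibitem{CKN2024}
J.-M.~Coron, A.~Koenig and H.-M.~Nguyen.
Lack of local controllability for a water-tank system when the time is not large enough.
\emph{Ann. Inst. H. Poincar\'e C Anal. Non Lin\'eaire}, 41(6):1327--1365, 2024.

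\bibitem{DPR1999}
F.~Dubois, N.~Petit and P.~Rouchon.
Motion planning and nonlinear simulations for a tank containing a fluid.
In \emph{Proceedings of the European Control Conference}, Karlsruhe, 1999.

\bibitem{FPZ1995}
C.~Fabre, J.-P.~Puel and E.~Zuazua.
Approximate controllability of the semilinear heat equation.
\emph{Proc. Roy. Soc. Edinburgh Sect. A}, 125(1):31--61, 1995.

\bibitem{Fan1952}
K.~Fan.
Fixed-point and minimax theorems in locally convex topological linear spaces.
\emph{Proc. Nat. Acad. Sci. U.S.A.}, 38:121--126, 1952.

\bibitem{Glicksberg1952}
I.~L.~Glicksberg.
A further generalization of the Kakutani fixed point theorem, with application to Nash equilibrium points.
\emph{Proc. Amer. Math. Soc.}, 3:170--174, 1952.

\bibitem{Hamilton1988}
R.~S.~Hamilton.
The Ricci flow on surfaces.
In \emph{Mathematics and general relativity}, Contemp. Math. 71, pages 237--262. American Mathematical Society, 1988.

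\bibitem{LiRao2003}
T.-T.~Li and B.-P.~Rao.
Exact boundary controllability for quasi-linear hyperbolic systems.
\emph{SIAM J. Control Optim.}, 41(6):1748--1755, 2003.

\end{thebibliography}

\end{document}
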